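\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\title{Local contractibility and simplicity for groups of contact homeomorphisms}
\author{Claude}
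\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of contact homeomorphisms of a closed connected contact manifold
is locally contractible, and that its identity component is simple. There is no
restriction on the dimension.

The argument uses commutators with a dilation flow, as in Humili\`ere's extension of the
Calabi invariant, together with Gromov's $h$-principle for contact immersions.
\end{abstract}

\section{Introduction}

\subsection{Contact homeomorphisms}

Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n+1\geq3$. We write
$\Cont(M)$ for its group of smooth contactomorphisms and $\Cont_0(M)$ for the identity
component. The latter is locally contractible in the smooth topology, and Rybicki
\cite{rybicki} proved that it is a simple group.

A \emph{contact homeomorphism} is a homeomorphism of $M$ which is a uniform limit of
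contactomorphisms. No condition is imposed on conformal factors. The name is justified by
the contact version of the Eliashberg--Gromov theorem: a diffeomorphism which is such a
limit preserves $\xi$ \cite{muller-spaeth}.

Choose a Euclidean structure on the bundle $\xi$, and let $d(x,y)$ be the infimum of the
lengths of the paths from $x$ to $y$ which are tangent to $\xi$. This is the
\emph{Carnot--Carath\'eodory distance}. It induces the usual topology of $M$. The
\emph{displacement} of a map $f$ on a set $A$ is
$$\norm{f}_A=\sup_{x\in A}d(x,f(x)),$$
and $A$ is omitted when it is the whole domain of $f$. Groups of homeomorphisms always
carry the topology of uniform convergence.

\subsection{Questions and results}

Two basic theorems about $\Homeo(M)$ are that it is locally contractible (\v{C}ernavski\u{\i}
\cite{cernavskii}, Edwards and Kirby \cite{edwards-kirby}) and that its identity component
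is simple (\cite{anderson,fisher} combined with \cite{edwards-kirby}). We are concerned
with their contact counterparts.

\begin{question}\label{question local}
Is the group of contact homeomorphisms locally contractible? Can its small elements be cut
into small pieces with prescribed supports?
\end{question}

\begin{question}\label{question simple}
Is its identity component a simple group?
\end{question}

The smooth theory is of no direct help. A $C^0$-small contactomorphism may have an
arbitrarily large derivative, so it does not come with a small isotopy or with a generating
function that one could cut off. There is nevertheless an easy case.

\begin{example}\label{example alexander}
Let $\phi$ be a compactly supported contactomorphism of the standard $\R^{2n+1}$, and let
$\delta_s$ be the contact dilation of ratio $s$. As $s$ decreases from $1$ to $0$, the
commutators $\delta_s\phi\delta_s^{-1}\phi^{-1}$ form a contact isotopy which starts at
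$\Id$ and converges uniformly to $\phi^{-1}$. This is the Alexander trick. It cannot be
repeated on $M$, where no flow is contracting at every point.
\end{example}

Our result involves three groups $G_1\subset G_2\subset G_3$, discussed in Section
\ref{section groups}:
\begin{description}
\item[$G_1$] is the closure of $\Cont_0(M)$ in $\Homeo(M)$.
\item[$G_2$] is the closure of $\Cont(M)$, that is, the group of contact homeomorphisms.
\item[$G_3$] consists of the homeomorphisms which, near each point, are uniform limits of
contact embeddings.
\end{description}
For an open set $V$, we denote by $G(V)$ the analogue of $G_1$ with compact supports in $V$
(Definition \ref{def GV}).

\begin{theo}\label{theo main}
Let $(M,\xi)$ be a closed connected contact manifold.
\begin{enumerate}[(1)]
\item The groups $G_1$, $G_2$ and $G_3$ are locally contractible.
\item The group $G_1$ is open in $G_2$ and in $G_3$, and it is the identity component of
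both.
\item For every open cover $V_1,\dots,V_m$ of $M$, there is a constant $C$ such that each
$\phi\in G_3$ close enough to $\Id$ can be written
$$\phi=\phi_1\circ\dots\circ\phi_m,\qquad \phi_i\in G(V_i),\qquad
\norm{\phi_i}\leq C\norm{\phi}.$$
\end{enumerate}
\end{theo}

\begin{theo}\label{theo algebra}
The group $G_1$ is simple. Moreover, every homomorphism from $G_1$ to a separable
topological group is continuous.
\end{theo}

Both questions thus have a positive answer. Statement (2) also says that, close to the
identity, local approximability by contact maps implies global approximability. We obtain
an isotopy extension theorem as well (Corollary \ref{corol isotopy}).

\begin{remark}
The closest earlier results that we know are the following. Fathi \cite{fathi} proved local
contractibility for volume preserving homeomorphisms, which include the symplectic
homeomorphisms of surfaces. Fragmentation with $C^0$ control for area preserving maps is due
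to Le Roux \cite{leroux} and to Entov, Polterovich and Py \cite{epp}. In contact geometry,
simplicity was known for smooth maps \cite{rybicki} and for a range of finite regularities
(Tsuboi \cite{tsuboi}). Contact homeomorphisms have been studied in particular by Usher
\cite{usher}, and their groups by Serraille and Stojisavljevi\'c \cite{serraille}. To the
best of our knowledge, Questions \ref{question local} and \ref{question simple} were open.
\end{remark}

\begin{remark}
The factors $\phi_i$ given by our proof need not be smooth when $\phi$ is. We make no claim
about smooth fragmentation with $C^0$ control, nor about symplectic homeomorphisms.
\end{remark}

\subsection{Motivation and method}

Question \ref{question simple} is the contact form of Fathi's question on area preserving
homeomorphisms of the disk \cite{fathi}. For the disk the answer is negative, by a theorem
of Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{chs}, and the obstruction is
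closely related to the Calabi invariant. Theorem \ref{theo algebra} shows that contact
homeomorphisms carry no obstruction of this kind.

Our starting point is an idea from Humili\`ere's work on the Calabi invariant
\cite{humiliere}. A homeomorphism $\phi$ has no preferred isotopy, but its commutator
$[\mu_t,\phi]$ with the Liouville flow is a canonical isotopy, which compares $\phi$ with
its rescaled copies. Humili\`ere uses this isotopy to compute an invariant of $\phi$. We use
it to make $\phi$ smaller. Two features are important for us. The commutator with a
compactly supported flow is compactly supported, even if $\phi$ is only defined on an open
set. And contact dilations, unlike Liouville flows, can be cut off.

The main step divides the displacement of a map by two. We tile the local model by boxes.
Near the walls of the tiling, we replace the map by its pull-back under a strongly expanding
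contact immersion. This replacement is carried out by commutators, along a regular homotopy.
Inside the boxes, we then take the commutator with a cut-off dilation. Repeating this step
at smaller and smaller scales gives the theorem.

Pulling back by an immersion of a punctured compact model is Kirby's torus trick
\cite{kirby,edwards-kirby}; our model is a Heisenberg nilmanifold. The torus trick fills
the puncture with the Schoenflies theorem, whose role is played here by the commutators. A
related way of avoiding that theorem is the wrapping construction in \cite{siebenmann}.

\section{The groups and the local model}\label{section groups}

\subsection{The groups}

In this subsection the contact manifolds need not be closed. For an open set $V$, let
$\Cont_0(V)$ be the group of time one maps of contact isotopies with compact support in $V$.
Contact isotopies are generated by contact Hamiltonians, which can be cut off. We freely use
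two standard consequences \cite{banyaga,geiges}: the extension of isotopies of contact
embeddings, and the fragmentation of elements of $\Cont_0(V)$ along an open cover.

\begin{definition}\label{def GV}
The group $G(V)$ consists of the homeomorphisms which are uniform limits of time one maps of
contact isotopies, all supported in one compact subset of $V$.
\end{definition}

Thus $G_1=G(M)$. If $V'\Subset V$, a homeomorphism which is a uniform limit of elements of
$G(V')$ belongs to $G(V)$.

\begin{definition}
A continuous injection $f$, from an open subset of a contact manifold to a contact manifold
of the same dimension, is a \textnormal{$C^0$-contact embedding} if every point has a
neighbourhood on which $f$ is a uniform limit of contact embeddings.
\end{definition}

This definition is modelled on the symplectic one of Buhovsky and Opshtein \cite{bo}. Recall
that if open embeddings $f_k$ converge to an open embedding $f$ uniformly on compact sets,
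then on every compact subset of the image of $f$ the inverses $f_k^{-1}$ are eventually
defined and converge uniformly to $f^{-1}$. Hence compositions and inverses of
$C^0$-contact embeddings are $C^0$-contact, and $G_3$ is a group.

Let $f$ be defined on $U$ and let $\theta$ have compact support in $U$. We extend
$f\theta f^{-1}$ by the identity outside $f(U)$. By the fact just recalled, this
homeomorphism depends continuously on $(f,\theta)$, as long as the support of $\theta$ stays
in a fixed compact subset of $U$.

\begin{lemma}\label{lemma conjugation}
If $f$ is a $C^0$-contact embedding of $U$ and $\theta\in G(U)$, then
$f\theta f^{-1}\in G(f(U))$.
\end{lemma}

\begin{proof}
First let $\theta\in\Cont_0(U)$. By fragmentation, we may assume that
$\theta\in\Cont_0(O)$, where $f$ is the uniform limit on $O$ of contact embeddings $f_k$.
For large $k$, the maps $f_k\theta f_k^{-1}$ are generated by isotopies supported in a fixed
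compact subset of $f(O)$, and they converge to $f\theta f^{-1}$.

In general, $\theta$ is a limit of maps $\theta_k\in\Cont_0(U')$ with $U'\Subset U$. Then
$f\theta f^{-1}$ is the limit of the maps $f\theta_kf^{-1}\in G(f(U'))$.
\end{proof}

\subsection{The Heisenberg group}

The local model is $\H=\R^{2n}\times\R$, with coordinates $(w,z)=(x,y,z)$ and product
$$(w,z)(w',z')=\Big(w+w',\;z+z'+\tfrac12\sum_i(x_iy_i'-y_ix_i')\Big).$$
The contact form $\alpha=dz-\frac12\sum_i(x_idy_i-y_idx_i)$ is left invariant. We give
$\xi=\ker\alpha$ the Euclidean structure $|dw|^2$, and $d$ is the resulting left invariant
distance. Open balls are connected and closed balls are compact. A contactomorphism whose
derivative has norm at most $L$ on $\xi$ is $L$-Lipschitz. The \emph{dilations}
$\delta_s(w,z)=(sw,s^2z)$, $s>0$, are contact automorphisms of $\H$ which multiply $d$ by
$s$. We write $K^r$ for the open $r$-neighbourhood of a set $K$.

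Put
$$\Gamma=\Z^{2n}\times\tfrac12\Z,\qquad
Q=[-\tfrac12,\tfrac12]^{2n}\times[-\tfrac14,\tfrac14],\qquad N=\Gamma\backslash\H.$$
Then $\Gamma$ is a lattice, the \emph{cells} $\gamma Q$, $\gamma\in\Gamma$, tile $\H$, and
$N$ is a closed contact manifold. We regard the interior of $Q$ as a subset of $N$. Its
complement $A$ is a polyhedron of codimension one, because left translations are affine
maps. The open sets
$$P(\sigma)=N\setminus\delta_\sigma Q,\qquad 0<\sigma<1,$$
form a basis of neighbourhoods of $A$. The preimage in $\H$ of a set $P\subset N$ is denoted
by $\wt P$.

\begin{lemma}\label{lemma onto}
Let $f$ be a continuous injection into $\H$, defined near the closed ball
$\overline B(x,3\eps)$ and with displacement at most $\eps$ on it. Then
$x\in f(B(x,3\eps))$.
\end{lemma}

\begin{proof}
The set $f(B(x,3\eps))$ is open by invariance of domain, and its frontier lies at distance
at least $2\eps$ from $x$. It meets the connected set $B(x,2\eps)$ at $f(x)$, so it contains
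that set.
\end{proof}

\subsection{Commutators with a flow}

\begin{lemma}\label{lemma commutator}
Let $f:U\to\H$ be a $C^0$-contact embedding with $\norm f\leq\eps$. Let $S$ be a compact set
with $S^{4\eps}\subset U$, and let $\theta$ be an $L$-Lipschitz map which belongs to a
contact isotopy starting at $\Id$ and supported in $S$. Then the commutator
$$[\theta,f]=\theta\circ(f\theta^{-1}f^{-1})$$
has the following properties.
\begin{enumerate}[(i)]
\item It belongs to $G(S^{2\eps})$, and $[\theta,f]\circ f=\theta f\theta^{-1}$ on $U$.
\item $\norm{[\theta,f]}\leq(L+1)\eps$.
\item It fixes every point $x$ such that $f$ fixes both $x$ and $\theta^{-1}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lemma conjugation}, applied on $S^\eps$, gives the first part of (i). The second
part and (iii) follow from the definition. By Lemma \ref{lemma onto} we have
$S\subset f(U)$, so that $[\theta,f]$ is the identity outside $f(U)$. At a point $f(x)$,
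with $x'=\theta^{-1}(x)$, its displacement is
$$d\big(f(x),\theta f(x')\big)\leq d\big(f(x),x\big)+d\big(\theta(x'),\theta f(x')\big)
\leq\eps+L\eps.\qedhere$$
\end{proof}

\section{Proof of the main theorem}

\subsection{Reduction to the local model}

We deduce Theorem \ref{theo main} from the next statement, which is proved in Section
\ref{section iteration}. Spaces of embeddings are given the uniform topology.

\begin{prop}\label{prop extension}
There is a constant $C_0$, depending only on $n$, with the following property. Let
$K\subset\H$ be compact, let $\eps>0$ and put $U=K^{C_0\eps}$. To each $C^0$-contact
embedding $f:U\to\H$ with $\norm f\leq\eps$ one can assign a path $(\Psi_t)_{t\in[0,1]}$ in
$G(U)$, starting at $\Id$ and continuous in $(t,f)$, such that:
\begin{enumerate}[(a)]
\item $\norm{\Psi_t}\leq C_0\eps$;
\item $\Psi_1\circ f=\Id$ on $K$;
\item if $f=\Id$ on $B(x,C_0\eps)\cap U$, then $\Psi_t(x)=x$ for all $t$.
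\end{enumerate}
\end{prop}

Property (c) allows us to use this result in one chart after another.

\begin{prop}\label{prop global}
Let $U\subset M$ be open, and let $V_1,\dots,V_m$ be open subsets of $U$ which cover a
compact set $K$. There are $C,\eps_1>0$ such that the following holds for every
$\eps\in(0,\eps_1]$. To each $C^0$-contact embedding $f:U\to M$ with $\norm f\leq\eps$ one
can assign paths $(\Psi^i_t)_{t\in[0,1]}$ in $G(V_i)$, starting at $\Id$ and continuous in
$(t,f)$, such that
$$\norm{\Psi^i_t}\leq C\eps\qquad\text{and}\qquad
\Psi^m_1\circ\dots\circ\Psi^1_1\circ f=\Id\ \text{ on }K.$$
These paths are constant when $f$ is the inclusion.
\end{prop}

\begin{proof}
We may assume that each $V_i$ is the domain of a Darboux chart. Indeed, we can refine the
cover, list first the charts assigned to $V_1$, then those assigned to $V_2$, and so on, and
group the factors at the end.

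Choose compact sets $K_i\subset V_i$ covering $K$, and $r>0$ such that the closed
$(m+1)r$-neighbourhood of $K_i$ lies in $V_i$. On this neighbourhood, small distances in $M$
and in the chart agree up to a bounded factor.

We construct embeddings $f_i=\Psi^i_1\circ f_{i-1}$, starting from $f_0=f$, such that
$\norm{f_i}\leq C_i\eps$ with $C_i$ independent of $f$ and $\eps$, and such that $f_i=\Id$
on the $(m-i+1)r$-neighbourhood of $K_1\cup\dots\cup K_i$. Given $f_i$, we apply Proposition
\ref{prop extension} to it in the chart $V_{i+1}$. The compact set is the closed
$(m-i)r$-neighbourhood of $K_{i+1}$, and the bound on the displacement is a fixed multiple
of $\eps$. This is possible if $\eps_1$ is small. By (b), $f_{i+1}=\Id$ on that compact set.
If $x$ is at distance less than $(m-i)r$ from $K_1\cup\dots\cup K_i$, then $f_i=\Id$ on
$B(x,r)$, and so $f_{i+1}(x)=x$ by (c), again for small $\eps_1$. The bound on
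$\norm{f_{i+1}}$ comes from (a). The last assertion also follows from (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo main}]
We use Proposition \ref{prop global} with $K=U=M$. For $\phi\neq\Id$, taking
$\eps=\norm\phi$ and $\phi_i=(\Psi^i_1)^{-1}$ gives (3). In particular $G_1$ contains a
neighbourhood of $\Id$ in $G_3$. So it is an open and closed subgroup of $G_2$ and of $G_3$.
It is connected, being the closure of $\Cont_0(M)$. This proves (2).

Now fix $\eps\leq\eps_1$. The homotopy
$(t,\phi)\mapsto\Psi^m_t\circ\dots\circ\Psi^1_t\circ\phi$ contracts the ball
$\{\norm\phi\leq\eps\}$ of $G_3$ to $\Id$. It fixes $\Id$ and stays within the ball of
radius $(mC+1)\eps$ of $G_1$. This proves (1).
\end{proof}

\begin{corol}\label{corol isotopy}
Let $f_t:U\to M$, $t\in[0,1]$, be $C^0$-contact embeddings depending continuously on $t$,
and let $K\subset U$ be compact. There is a path $(F_t)$ in $G_1$ such that $F_0=\Id$ and
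$F_t\circ f_0=f_t$ on $K$.
\end{corol}

\begin{proof}
Fix $s$. For $t$ near $s$, the map $f_tf_s^{-1}$ is close to the inclusion on a fixed
neighbourhood of $f_s(K)$. Proposition \ref{prop global} gives $E_t\in G_1$, continuous in
$t$, with $E_tf_t=f_s$ on $K$. Hence $E_t^{-1}E_{t'}f_{t'}=f_t$ on $K$ for $t,t'$ near $s$.
Finitely many such paths can be composed to cover $[0,1]$.
\end{proof}

\subsection{Reduction to a single step}\label{section iteration}

The heart of the paper is the following approximate form of Proposition
\ref{prop extension}.

\begin{prop}\label{prop halving}
There is a constant $R>5$, depending only on $n$, with the following property. Let
$K\subset\H$ be compact, let $\eps>0$ and put $U=K^{R\eps}$. To each $C^0$-contact embedding
$f:U\to\H$ with $\norm f\leq\eps$ one can assign a path $(\psi_t)_{t\in[0,1]}$ in
$G(K^{(R-5)\eps})$, starting at $\Id$ and continuous in $(t,f)$, such that:
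\begin{enumerate}[(a)]
\item $\norm{\psi_t}\leq R\eps$;
\item $\norm{\psi_1\circ f}_K\leq\eps/2$;
\item if $f=\Id$ on $B(x,R\eps)\cap U$, then $\psi_t(x)=x$ for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop extension}, assuming Proposition
\ref{prop halving}]
Take $C_0=3R$. Put $\eps_k=2^{-k}\eps$, and let $K_k$ be the closed
$2R\eps_k$-neighbourhood of $K$. Then $(K_{k+1})^{R\eps_k}\subset K_k$.

We define embeddings $f_k=\Phi_k\circ f$ with $\norm{f_k}_{K_k}\leq\eps_k$, starting from
$\Phi_0=\Id$. Given $f_k$, let $(\psi^k_t)$ be the path that Proposition \ref{prop halving}
assigns to it, for the compact set $K_{k+1}$ and the number $\eps_k$. We set
$\Phi_{k+1}=\psi^k_1\circ\Phi_k$. By (a), the maps $\Phi_k$ converge uniformly to a
continuous map $\Phi$, at a rate independent of $f$. By construction, $\Phi\circ f=\Id$ on
$K$.

We must check that $\Phi$ is injective. Both $K$ and the support of $\psi^k_1$ lie in
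$K^{(2R-5)\eps_k}$, and Lemma \ref{lemma onto} shows that this set is contained in
$f_k(K_k)=\Phi_k(f(K_k))$. Consequently,
$$y\notin f(K_k)\quad\Longrightarrow\quad\Phi_{k+1}(y)=\Phi_k(y)\notin K.$$
The sets $f(K_k)$ decrease to $f(K)$. So for $y\notin f(K)$ we have
$\Phi(y)=\Phi_k(y)\notin K$ for all large $k$. It follows that $\Phi$ maps
$\H\setminus f(K)$ injectively into $\H\setminus K$. On $f(K)$ it equals $f^{-1}$. Thus
$\Phi$ is a continuous injection which is the identity outside a compact set, hence a
homeomorphism. All the $\Phi_k$ lie in $G(K^{2R\eps})$, so $\Phi\in G(U)$.

Let $\Psi_t$ run through the path $s\mapsto\psi^k_s\circ\Phi_k$ while $t$ runs through
$[1-2^{-k},1-2^{-k-1}]$, and put $\Psi_1=\Phi$. Since the rate of convergence is uniform,
$\Psi_t$ is continuous in $(t,f)$. Its displacement is at most $\sum_kR\eps_k=2R\eps$.

Finally, suppose that $f=\Id$ on $B(x,C_0\eps)\cap U$. By induction and (c), $f_k$ is the
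identity on $B(x,2R\eps_k)\cap U$, and $\psi^k_t$ is the identity on $B(x,R\eps_k)$. Hence
$\Psi_t(x)=x$.
\end{proof}

\subsection{Contracting the cells and expanding the walls}

Proposition \ref{prop halving} requires two lemmas about smooth maps. The first provides a
cut-off dilation whose Lipschitz constant stays bounded for all time.

\begin{lemma}\label{lemma collapse}
For every $\tau\in(0,1)$, there are a constant $L$, a neighbourhood $O$ of $\delta_\tau Q$
and a contact isotopy $(\Theta_t)_{t\geq0}$ starting at $\Id$ and supported in a compact
subset of the interior of $Q$, such that each $\Theta_t$ is $L$-Lipschitz and equals
$\delta_{e^{-t}}$ on $O$.
\end{lemma}

\begin{proof}
For an even integer $p$, put
$$\rho(w,z)=\Big(\sum_i(2w_i)^{2p}+(4z)^p\Big)^{1/2p}.$$
This function is smooth away from the origin, it satisfies $\rho\circ\delta_s=s\rho$, and
$\{\rho<1\}$ lies in the interior of $Q$. For large $p$ we can choose $a<b<1$ such that
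$\delta_\tau Q\subset O:=\{\rho<a\}$. Let $\chi$ be a smooth function which vanishes on
$[0,a]$, is positive on $(a,\infty)$ and equals $1$ on $[b,\infty)$.

The generator $Y$ of the flow $\delta_{e^t}$ has contact Hamiltonian $\alpha(Y)=2z$. The
contact vector field with Hamiltonian $2z\chi(\rho)$ is
$$W=\chi(\rho)\,Y+2z\chi'(\rho)\,Z,$$
where $Z\in\xi$ is defined by $\iota_Zd\alpha=-d\rho$ on $\xi$. Since
$d\rho(Z)=-d\alpha(Z,Z)=0$, we get
\begin{equation}\label{eq rho}
d\rho(W)=\chi(\rho)\rho.
\end{equation}
Let $g^t$ be the flow of $W$. For $t\geq0$, it is the identity on $\{\rho\leq a\}$ and
equals $\delta_{e^t}$ on $\{\rho\geq b\}$.

Let $m(x)$ be the maximum of $\frac{d}{dt}\big|_{t=0}|Dg^t(v)|$ over unit vectors
$v\in\xi_x$. The function $m$ is continuous, vanishes on $\{\rho\leq a\}$ and equals $1$ on
$\{\rho\geq b\}$. So it is bounded, and for some $a'>a$ it is at most $1$ outside the shell
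$\{a'\leq\rho\leq b\}$. By \eqref{eq rho}, the time that an orbit spends in this shell is
uniformly bounded. Therefore, for some $L$,
$$|Dg^t(v)|\leq|v|\exp\int_0^tm(g^sx)\,ds\leq Le^t|v|\qquad(v\in\xi_x,\ t\geq0).$$
The maps $\Theta_t=\delta_{e^{-t}}\circ g^t$ have the required properties.
\end{proof}

The second lemma relies on the $h$-principle. Let $(V,\alpha_V)$ and $(V',\alpha_{V'})$ be
contact manifolds of the same dimension. A \emph{formal contact immersion} is a fibrewise
isomorphism $F:TV\to TV'$, covering a continuous map, such that $F^*\alpha_{V'}=c\,\alpha_V$
for a positive function $c$, and $F^*d\alpha_{V'}=c\,d\alpha_V$ on $\ker\alpha_V$.

\begin{theo}[Gromov {\cite[\S3.4.3]{gromov}}; see also {\cite[\S16.1]{em}}]
\label{theo gromov}
Let $A\subset V$ be a compact polyhedron of positive codimension.
\begin{enumerate}[(i)]
\item On a small enough neighbourhood of $A$, any given formal contact immersion is
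homotopic, through formal contact immersions, to the derivative of a contact immersion.
\item If two contact immersions defined near $A$ have derivatives which are homotopic
through formal contact immersions, then on a smaller neighbourhood of $A$ they are joined by
a smooth path of contact immersions.
\end{enumerate}
\end{theo}

In the next statement, it is essential that $\sigma$ does not depend on $\Lambda$.

\begin{lemma}\label{lemma expand}
There is $\sigma\in(0,1)$ such that, for every $\Lambda>0$, there is a smooth path of
contact immersions $j_t:P(\sigma)\to N$, $t\in[0,1]$, where $j_0$ is the inclusion and
$$|Dj_1(v)|\geq\Lambda|v|\qquad\text{for all }v\in\xi.$$
\end{lemma}

\begin{proof}
We trivialize $T\H$ and $TN$ by left invariant vector fields. A formal contact immersion
between open subsets of these manifolds is then a pair, made of a continuous map and of a
function with values in a fixed group of matrices $\mathcal S$. The derivative of $\delta_s$
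is the constant matrix $D\delta_s=\mathrm{diag}(s,\dots,s,s^2)$, which lies in $\mathcal S$
for $s>0$.

\medskip\noindent\emph{Construction of the expanding immersion.} Apply Theorem
\ref{theo gromov}(i) to a constant map $N\to\H$ and to the identity matrix. We obtain a
contact immersion $\iota:P(\sigma_0)\to\H$, for some $\sigma_0$, such that
$D\iota:P(\sigma_0)\to\mathcal S$ is homotopic to the identity matrix. We fix
$\sigma_0<\sigma_1<\sigma<1$, and we view $\iota$ as a $\Gamma$-invariant map on
$\wt P(\sigma_0)$.

We now deform the holonomy of $\iota$, in the manner of the Ehresmann--Thurston principle.
For $s\geq0$, define by means of the group law
$$u_s(x)=\delta_s(x)\,\iota(x),$$
where $\delta_0$ is the trivial homomorphism. Then
$$u_s(\gamma x)=\delta_s(\gamma)u_s(x)\quad(\gamma\in\Gamma),\qquad
Du_s=\mathrm{Ad}_{\iota(x)^{-1}}D\delta_s+D\iota.$$
So the forms $u_s^*\alpha$ descend to $P(\sigma_0)$. They depend smoothly on $s$, and
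$u_0^*\alpha$ defines $\xi$. For small $s$, the map $u_s$ is an immersion over
$P(\sigma_1)$. Gray's argument then gives, for small $s$, a smooth family of embeddings
$\kappa_s:\overline{P(\sigma)}\to P(\sigma_1)$, starting at the inclusion, such that
$\kappa_s^*u_s^*\alpha$ defines $\xi$.

Lift this family to $\H$, starting at the inclusion, and put $v_s=u_s\circ\kappa_s$. These
are contact immersions, and $v_s(\gamma x)=\delta_s(\gamma)v_s(x)$. Their derivatives
descend to the compact set $\overline{P(\sigma)}$ and depend continuously on $s$, with
$Dv_0=D\iota$. Hence there is $c>0$ such that $|Dv_s(v)|\geq c|v|$ on $\xi$ for all small
$s$.

For $s>0$, the map $\delta_{1/s}\circ v_s$ commutes with $\Gamma$. It thus induces a contact
immersion $j:P(\sigma)\to N$, with $|Dj(v)|\geq(c/s)|v|$ on $\xi$. We choose $s$ so small
that $c/s\geq\Lambda$.

\medskip\noindent\emph{Construction of the path.} The function $Dj=D\delta_{1/s}\,Dv_s$ is
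homotopic in $\mathcal S$ to $D\iota$, hence to the identity matrix. Moreover, a map which
commutes with $\Gamma$ has the form $x\mapsto x\,b(x)$ for a $\Gamma$-invariant map $b$ into
the contractible space $\H$. So $j$ is homotopic to the inclusion. By Theorem
\ref{theo gromov}(ii), there is a path of contact immersions $h_t$ from the inclusion to
$j$, defined on $P(\sigma')$ for some $\sigma'\in(\sigma,1)$ which may depend on $\Lambda$.

To return to $P(\sigma)$, we cut off the dilations. This gives a contact isotopy $k_t$ of
$N$, supported in the interior of $Q$, which acts on $\delta_\sigma Q$ by dilations whose
ratio increases from $1$ to $\sigma'/\sigma$. Then $k_t(P(\sigma))\subset P(\sigma)$ and
$k_1(P(\sigma))=P(\sigma')$. The three paths $k_t$, $h_t\circ k_1$ and $j\circ k_{1-t}$ are
defined on $P(\sigma)$. Their concatenation, smoothly reparametrized, joins the inclusion to
$j$.
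\end{proof}

\subsection{Proof of Proposition \ref{prop halving}}

The statement is invariant under conjugation by dilations. It is therefore enough to prove
it for a single value of $\eps$ depending only on $n$, and for all $K$. We first make a
number of choices that involve neither $K$, nor $f$, nor $\eps$. The number $\eps$ is then
taken small with respect to all of them.

\paragraph{Choices.} Let $\sigma$ be given by Lemma \ref{lemma expand}. Choose neighbourhoods
of $A$
$$P(\tau)=P_1\Subset P_2\Subset P_3\Subset P_4\Subset P(\sigma).$$
Let $L$, $O$ and $\Theta_t$ be given by Lemma \ref{lemma collapse} for this $\tau$. Let
$j_t$ be given by Lemma \ref{lemma expand} for $\Lambda=2L$. We lift $j_t$ to a path of
$\Gamma$-equivariant immersions $\wt P(\sigma)\to\H$ starting at the inclusion, for which we
keep the same notation.

Since $\overline{P_4}$ is compact, there are $r>0$ and $L_1\geq1$ such that, for all $t$ and
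all $x\in\wt P_4$, the map $j_t$ is defined and injective on $B(x,r)$ and satisfies
$|Dj_t(v)|\geq|v|/L_1$ there, for $v\in\xi$.

When $t$ is close to $t'$, the immersion $j_t$ factors near $\overline{P_2}$ as $j_{t'}$
composed with a contact embedding close to the inclusion. By compactness and isotopy
extension, we find a subdivision $0=t_0<\dots<t_q=1$ and contact isotopies
$(\hat\theta_{i,t})_{t\in[t_i,t_{i+1}]}$ of $N$, starting at $\Id$ and supported in $P_3$,
whose lifts to $\H$ satisfy
\begin{equation}\label{eq factor}
j_t=j_{t_i}\circ\hat\theta_{i,t}\qquad\text{on }\wt P_2.
\end{equation}
Let $H_{i,t}$ be their contact Hamiltonians, viewed as $\Gamma$-invariant functions on $\H$.

These isotopies will be truncated. Fix a compactly supported smooth function $\beta$ on $\H$
whose translates under $\Gamma$ form a partition of unity. For a finite set
$F\subset\Gamma$, put $\chi_F(x)=\sum_{\gamma\in F}\beta(\gamma^{-1}x)$. The derivatives of
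$\chi_FH_{i,t}$ along left invariant vector fields, of any given order, are bounded
independently of $F$. Hence the isotopies generated by these Hamiltonians, and their
inverses, are $L_2$-Lipschitz and have displacement less than $D$, with $L_2$ and $D$
independent of $F$. We increase $D$ so that it also exceeds the diameters of $Q$ and of the
support of $\beta$, the displacements of the $\hat\theta_{i,t}$, and the displacements of
the $j_t$ on $\wt P_4$.

We will prove the proposition with $R=8D/\eps$, so that $U=K^{8D}$. Given $K$, choose $F$
such that $\chi_F$ equals $1$ on $K^{4D}$ and has support in $K^{5D}$. Let $\theta_{i,t}$ be
the isotopy generated by $\chi_FH_{i,t}$. It is supported in $\wt P_3\cap K^{5D}$, and it
coincides with $\hat\theta_{i,t}$ on $K^{3D}$.

\paragraph{Pulling back.} Let $f:U\to\H$ be a $C^0$-contact embedding with
$\norm f\leq\eps$, and put $\Omega=\wt P_4\cap K^{6D}$. For $x\in\Omega$, the point $j_t(x)$
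lies in $U$. A shortest path tangent to $\xi$ from $j_t(x)$ to $f(j_t(x))$ lifts through
$j_t$ to a path from $x$ of length at most $L_1\eps<r$. So there is a unique point
$g_t(x)\in B(x,r)$ such that
$$j_t(g_t(x))=f(j_t(x)),$$
and the lengths of the lifted paths give
\begin{equation}\label{eq pullback}
\norm{g_t}\leq L_1\eps,\qquad\norm{g_1}\leq\frac{\eps}{2L}.
\end{equation}
The map $g_t$ is injective. Indeed, if $g_t(x)=g_t(x')$, then $j_t(x)=j_t(x')$ and
$d(x,x')\leq2L_1\eps<r$, so $x=x'$. Locally, $g_t$ is the composition of $j_t$, $f$ and a
local inverse of $j_t$. It is therefore a $C^0$-contact embedding of $\Omega$. It depends
continuously on $f$, and $g_0=f$ on $\Omega$.

We claim that, for $t\in[t_i,t_{i+1}]$,
\begin{equation}\label{eq conjugate}
g_t=\theta_{i,t}^{-1}\circ g_{t_i}\circ\theta_{i,t}\qquad\text{on }\wt P_1\cap K^{2D}.
\end{equation}
Let $x$ be in this set, and write $x'=g_t(x)$ and $\theta=\theta_{i,t}$. Both $x$ and $x'$
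lie in $\wt P_2\cap K^{3D}$. By \eqref{eq factor},
$$j_{t_i}(\theta x')=j_t(x')=f(j_t(x))=f(j_{t_i}(\theta x)).$$
Also $\theta x\in\Omega$ and $d(\theta x,\theta x')\leq L_2L_1\eps<r$. By uniqueness,
$\theta x'=g_{t_i}(\theta x)$, which is \eqref{eq conjugate}.

\paragraph{First half of the path: the walls.} Lemma \ref{lemma commutator} applies to
$g_{t_i}$ and $\theta_{i,t}^{-1}$, because $\wt P_3\cap K^{5D}$ stays at a distance from the
complement of $\Omega$ which is bounded below independently of $K$. Starting from $c_0=\Id$,
define
$$c_t=[\theta_{i,t}^{-1},g_{t_i}]\circ c_{t_i}\qquad\text{for }t\in[t_i,t_{i+1}].$$
This is a path in $G(K^{6D})$, continuous in $(t,f)$. It satisfies $\norm{c_t}\leq L_3\eps$,
where $L_3=q(L_2+1)L_1$.

By \eqref{eq conjugate}, Lemma \ref{lemma commutator}(i) and induction on $i$, we have
$c_t\circ f=g_t$ on $\wt P_1\cap K^{2D}$. In view of \eqref{eq pullback}, the $C^0$-contact
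embedding $f'=c_1\circ f$ of $U$ satisfies
\begin{equation}\label{eq walls}
\norm{f'}\leq(L_3+1)\eps,\qquad\norm{f'}_{\wt P_1\cap K^{2D}}\leq\frac{\eps}{2L}.
\end{equation}

\paragraph{Second half of the path: the cells.} Let $\mu_t$ be equal to
$\gamma\Theta_t\gamma^{-1}$ on each cell $\gamma Q$ that meets $K$, and to the identity
elsewhere. This is a contact isotopy supported in $K^D$. It preserves every cell, and each
$\mu_t$ is $L$-Lipschitz. Define $T$ by $e^T=2(L_3+1)$. We continue the path $c_t$ by
$$[\mu_t,f']\circ c_1,\qquad t\in[0,T],$$
and we let $(\psi_t)_{t\in[0,1]}$ be the whole path, reparametrized. By Lemma
\ref{lemma commutator}, it lies in $G(K^{6D})\subset G(K^{(R-5)\eps})$, and its displacement
is at most $\big(L_3+(L+1)(L_3+1)\big)\eps$. For small $\eps$ this is less than $8D=R\eps$,
which proves (a).

For (b), note that $\psi_1\circ f=\mu_Tf'\mu_T^{-1}$. Let $x\in K$, let $\gamma Q$ be a cell
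containing $x$, and put $y=\mu_T^{-1}(x)\in\gamma Q$. We have to bound
$$\Delta=d\big(\mu_T(y),\mu_T(f'(y))\big).$$
If $y\notin\gamma\delta_\tau Q$, then $y\in\wt P_1\cap K^{2D}$, and \eqref{eq walls} gives
$\Delta\leq L\cdot\eps/(2L)=\eps/2$. If $y\in\gamma\delta_\tau Q$, then $y$ and $f'(y)$ both
lie in $\gamma O$, since $\eps$ is small. On that set $\mu_T$ multiplies distances by
$e^{-T}$, so $\Delta\leq e^{-T}(L_3+1)\eps=\eps/2$.

For (c), suppose that $f=\Id$ on $B(x,8D)\cap U$. Then every $g_t$ is the identity on
$B(x,7D)\cap\Omega$. The commutators which define $c_t$ are supported in $\Omega$, and by
Lemma \ref{lemma commutator}(iii) they fix $B(x,6D)$ pointwise. Hence $c_t=\Id$ on $B(x,6D)$
and $f'=\Id$ on $B(x,6D)\cap U$. The same lemma now shows that $[\mu_t,f']$ fixes $x$. This
ends the proof of Proposition \ref{prop halving}, and of Theorem \ref{theo main}.\qed

\section{Algebraic consequences}

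We now prove Theorem \ref{theo algebra}. Once fragmentation is available, the arguments are
those of Anderson and Fisher \cite{anderson,fisher} for simplicity, and those of Rosendal
and Mann \cite{rosendal,mann} for automatic continuity. We give them in full, since all the
maps involved must be contact homeomorphisms.

\subsection{Simplicity}

A \emph{box} is an open subset of $M$ which is contactomorphic to the interior of $Q$. A
\emph{multibox} is a finite union of disjoint boxes. Every compact subset of a box $V$ can
be sent into any nonempty open subset of $V$ by an element of $\Cont_0(V)$, and into any
nonempty open subset of $M$ by an element of $\Cont_0(M)$. Indeed, these groups act
transitively on $V$ and on $M$, and a cut-off dilation brings the compact set as close as we
wish to the centre of the box.

\begin{lemma}\label{lemma perfect}
If $V$ is a multibox, every element of $G(V)$ is a commutator in $G(V)$.
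\end{lemma}

\begin{proof}
We may work in each component, so let $V$ be the interior of $Q$. Choose a small open set
$B\subset\delta_{1/2}Q$ whose images under the powers of $\delta_{1/2}$ are pairwise
disjoint. Choose $b\in\Cont_0(V)$ equal to $\delta_{1/2}$ on $\delta_{1/2}Q$. After a
conjugation, the given element $\phi$ lies in $G(B)$. The product
$a=\prod_{k\geq0}b^k\phi b^{-k}$ converges uniformly to a homeomorphism, so $a\in G(V)$. We
have $\phi=aba^{-1}b^{-1}$.
\end{proof}

Let $\mathcal N$ be a normal subgroup of $G_1$ containing some $g\neq\Id$, and choose a box
$V$ disjoint from $g(V)$. For $a,b\in G(V)$, the map $ga^{-1}g^{-1}$ commutes with $a$ and
$b$, so that
$$[a,b]=[[a,g],b]\in\mathcal N.$$
By Lemma \ref{lemma perfect}, $\mathcal N$ contains $G(V)$. By conjugation, it contains
$G(V')$ for every box $V'$. Theorem \ref{theo main}(3) then shows that $\mathcal N$ is open.
As $G_1$ is connected, $\mathcal N=G_1$.\qed

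\subsection{Automatic continuity}

Let $W$ be a symmetric subset of $G_1$ such that countably many translates $g_lW$ cover
$G_1$. We show that $W^k$ is a neighbourhood of $\Id$, for some $k$ independent of $W$. By
Rosendal and Solecki \cite{rosendal-solecki}, this property implies that every homomorphism
to a separable topological group is continuous.

The group $G_1$ is closed in $\Homeo(M)$, so Baire's theorem applies to it. The closure of
$W$ thus has an interior point, and $W^2$ is dense in a ball $\{\norm\phi<\eta\}$.

We can cover $M$ by $m$ multiboxes whose components have diameter less than $\eta$, with $m$
independent of $\eta$. To see this, note that the interiors of the sets $\gamma\delta_2Q$
cover $\H$ and that each meets a bounded number of the others. They can therefore be sorted
into a bounded number of families of disjoint sets. We shrink this cover by a dilation and
use it in finitely many fixed Darboux charts. By Theorem \ref{theo main}(3), it now suffices
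to prove that $G(V)\subset W^{12}$ for each of these multiboxes $V$, and then $k=12m$ will
do.

\begin{lemma}\label{lemma diagonal}
Every multibox $V$ contains a multibox $V'$, with one component in each component of $V$,
such that every $\phi\in G(V')$ coincides on $V'$ with an element of $W^2\cap G(V)$.
\end{lemma}

\begin{proof}
Choose pairwise disjoint multiboxes $V^l$ of this kind, lying in a fixed compact subset of
$V$, whose components have diameters tending to $0$. Suppose that for each $l$ some
$\phi_l\in G(V^l)$ coincides on $V^l$ with no element of $g_lW\cap G(V)$. The product of all
the $\phi_l$ belongs to $G(V)$ and to some $g_lW$, which is absurd.

So there is $l$ such that each $\phi\in G(V^l)$ coincides on $V^l$ with some
$w_\phi\in g_lW\cap G(V)$. Take $V'=V^l$ and the element $w_{\Id}^{-1}w_\phi$.
\end{proof}

Applying the lemma twice, we get $V''\subset V'\subset V$. Let $a,b\in G(V'')$. Choose
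$a'\in W^2$ equal to $a$ on $V'$, and $b'\in W^2\cap G(V')$ equal to $b$ on $V''$. Then
$a^{-1}a'$ commutes with $b'$, and $b^{-1}b'$ commutes with $a$. Hence
$[a,b]=[a,b']=[a',b']$, and Lemma \ref{lemma perfect} gives $G(V'')\subset W^8$.

Finally, let $\phi\in G(V)$, say $\phi\in G(V_0)$ with $V_0\Subset V$. Some
$u\in\Cont_0(V)$ sends $\overline{V_0}$ into $V''$. Since $\norm u<\eta$, some $w\in W^2$
does the same. By Lemma \ref{lemma conjugation}, $w\phi w^{-1}\in G(V'')$. Therefore
$\phi\in W^{12}$.\qed

\section{Examples on the nilmanifold}

We end with two examples on $M=N$. They show that $G_1$ can be strictly larger than
$\Cont_0(M)$ and strictly smaller than $G_2$.

\subsection{Lifts of fibered rotations}

These maps are contact versions of the fibered rotations considered in \cite{humiliere}.
Identify $\R^{2n}$ with $\mathbb C^n$ and put $u=|w|^2/2$. Let $\varrho$ be a continuous
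integrable function on $(0,\infty)$, which vanishes for $u\geq1/16$ and satisfies
$u\varrho(u)\to0$ as $u\to0$. The formula
$$(w,z)\longmapsto
\Big(e^{i\varrho(u)}w,\;z+u\varrho(u)+\int_u^\infty\varrho(s)\,ds\Big)$$
defines a homeomorphism of $N$, supported in the tube $\{|w|<1/2\}$ around the circle
$\{w=0\}$. If $\varrho$ is smooth and vanishes near $0$, this map preserves $\alpha$, and
scaling $\varrho$ shows that it lies in $\Cont_0(N)$. In general it lies in $G_1$, as one
sees by truncating and smoothing $\varrho$.

When $\varrho(u)=u^{-1/2}$ near $0$, the map fails to be differentiable along a whole
circle. By Theorem \ref{theo main}, it is still a product of contact homeomorphisms
supported in arbitrarily small boxes.

\subsection{Other components}

On every closed connected contact manifold, the quotient $G_2/G_1$ is discrete by Theorem
\ref{theo main}. It is countable, because $\Homeo(M)$ is a separable metric space.

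It can be infinite. For $B\in\mathrm{Sp}(2n,\Z)$, the automorphism $(w,z)\mapsto(Bw,z)$
preserves $\alpha$ and $\Gamma$. It induces a contactomorphism of $N$, which acts by $B$ on
$H_1(N;\R)=\R^{2n}$. The connected group $G_1$ acts trivially on homology, so
$\mathrm{Sp}(2n,\Z)$ embeds in $G_2/G_1$.

\end{document}
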